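\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}

\begin{document}
\title{On the Erd\H{o}s--Tur\'an Problem for Polynomial Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s and Tur\'an conjectured that the pairwise sums of $n$ positive integers have at least $n^{1-o(1)}$ distinct prime factors. We consider the same problem for the values of a polynomial $f\in\ZZ[x,y]$ of total degree $D$ without factors in one variable. If $f$ does not contain both $x^D$ and $y^D$, we prove that its values on any $n$ integers generate a multiplicative group of rank $\gg n$. In particular they have $\gg n$ prime factors. The size of the integers is unrestricted, and the order $n$ of the rank is exact for polynomials such as $x^2+y$. We also prove versions for two sets. The original conjecture for $x+y$ is obtained only for sets whose elements vary in logarithmic size. The proofs use potential theory on the projective line.
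\end{abstract}

\section{Introduction}

Let $A$ be a set of $n$ positive integers, and let $s$ be the number of primes which divide a sum of two distinct elements of $A$. In 1934 Erd\H{o}s and Tur\'an \cite{ET} proved that $s\gg\log n$, and they conjectured that
\begin{equation}\label{eq:et}
s\gg_\varepsilon n^{1-\varepsilon}\qquad\text{for every }\varepsilon>0.
\end{equation}
The set $\{1,\dots,n\}$ shows that $s$ can be as small as $O(n/\log n)$.

The problem has since been studied with $a+b$ replaced by a polynomial $f(a,b)$. Gy\H{o}ry--S\'ark\"ozy--Stewart \cite{GSS} obtained a logarithmic lower bound for $ab+1$. F\"uredi--Gyarmati \cite{FG} obtained logarithmic bounds for $a^2\pm ab+b^2$ and for a class of polynomials with positive coefficients, and they raised the problem for general $f$. We know of no bound in the literature which reaches the strength of (\ref{eq:et}) for such a class of polynomials and for arbitrary sets.

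We settle the analogue of (\ref{eq:et}) for all polynomials outside a family which can be read off from the Newton polygon. Suppose that $f$ has total degree $D$, has no factor in one variable, and does not contain both $x^D$ and $y^D$. Theorem \ref{thm1} gives, for every sufficiently large finite set $A\subset\ZZ$,
\begin{equation}\label{eq:main}
\operatorname{rank}\,\langle f(a,b)\ne0 : a,b\in A,\ a\ne b\rangle\geq c|A|,
\end{equation}
where the group is taken in $\QQ^\times$ and $c>0$ depends only on $f$. The rank is at most the number of prime factors, so (\ref{eq:main}) is stronger than the analogue of (\ref{eq:et}). For many $f$, the bound (\ref{eq:main}) is best possible up to the constant.

We do not prove (\ref{eq:et}) itself. The polynomial $x+y$ belongs to the excluded family, and (\ref{eq:main}) is false for it. What we obtain for sums is Corollary \ref{cor3}: if the pairwise sums of $n$ integers have $o(n)$ prime factors, then almost all of the integers have asymptotically the same logarithmic size.

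The proof compares a set of arguments $a$ with the set of roots of the polynomials $f(x,b)$. If the values $f(a,b)$ have small rank, then the product formula forces these two sets to be distributed alike at the infinite place. The Newton polygon shows that they are not.

Several ingredients go back to earlier work. Counting congruences inside a set by means of its differences is the principle of Gallagher's larger sieve \cite{Ga}. The closest predecessor is the work of Ruzsa \cite{Ru}, who obtained essentially linear bounds for the greatest prime factor of $a+b$ when the elements are bounded by a power of $n$; see also \cite{St}. The positivity which we use is that of the energy pairing of Favre--Rivera-Letelier \cite{FRL} and Baker--Rumely \cite{BR}. As we recall it, the bound $s\gg n^{1/2}$ announced in 2026 for Problem 126 of \cite{Bl} also rests on positivity of a logarithmic kernel. None of these results is needed below. The points specific to our argument are an energy gap proportional to the height, which removes all dependence on the size of the elements, and a reweighting of the primes, which replaces their number by the rank.

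Section \ref{sec2} sets up the problem and gives upper bounds, and Section \ref{sec3} contains the results. We treat the finite places in Section \ref{sec4} and the infinite place in Section \ref{sec5}. The two are combined in Section \ref{sec6}.

We write $v_p$ for the $p$-adic valuation, extended in some fixed way to $\bar\QQ$. The letter $C$ denotes positive constants depending only on $f$, unless we indicate otherwise. All constants are effective. Sums over $a\ne a'$ or $b\neq b'$ run over ordered pairs.

\section{The problem for polynomials}\label{sec2}

In this section we introduce the quantities to be estimated, and we give examples which limit what can be true.

Let $f\in\ZZ[x,y]$, and let $A,B\subset\ZZ$ be finite. We denote by $r_f(A,B)$ the rank of the subgroup of $\QQ^\times$ generated by the non-zero values $f(a,b)$ with $a\in A$ and $b\in B$. We define $r_f(A)$ in the same way, using the pairs of distinct elements $a,b\in A$. Let $\omega_f(A)$ be the number of primes dividing one of these non-zero values, and let $P_f(A)$ be the largest such prime. Then $r_f(A)\le\omega_f(A)$.

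We call $f$ \emph{mixed} if it is non-constant and has no non-constant factor in $\QQ[x]$ or in $\QQ[y]$. The conjecture (\ref{eq:et}) has the following analogue for a mixed polynomial $f$.

\medskip
\noindent{\bf Conjecture $(ET_f)$.} \emph{For each $\varepsilon>0$, every sufficiently large finite set $A\subset\ZZ$ satisfies $\omega_f(A)\geq|A|^{1-\varepsilon}$.}
\medskip

For two sets the relevant parameter is $\min(|A|,|B|)$. Indeed Gy\H{o}ry--Stewart--Tijdeman \cite{GST} showed that the sums $a+b$ have $\gg\log|A|$ prime factors whenever $|B|\ge2$, and Erd\H{o}s--Stewart--Tijdeman \cite{EST} showed that for $|B|=2$ no power of $|A|$ can be expected.

Let $f$ be mixed, and put $d=\deg_xf$ and $d'=\deg_yf$. We call $f$ \emph{triangular} if every monomial $x^iy^j$ of $f$ satisfies
$$i/d+j/d'\le1.$$
In that case $x^d$ and $y^{d'}$ occur in $f$. Thus a mixed polynomial of total degree $D$ contains both $x^D$ and $y^D$ if and only if it is triangular with $d=d'$. A polynomial containing the monomial $x^dy^{d'}$ is never triangular.

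\begin{proposition}\label{propupper}
The following statements hold.
\begin{itemize}
\item[(i)] If the exponents of the monomials of $f$ lie on a line, then the set $A=\{2,4,\dots,2^n\}$ satisfies $r_f(A)\le Cn$.
\item[(ii)] If $f=x+y$ and $A=\{1,\dots,n\}$, then $r_f(A)\ll n/\log n$.
\item[(iii)] If $f=x-y^2$, $A=\{1,4,\dots,n^2\}$ and $B=\{1,\dots,n\}$, then $r_f(A,B)\ll n/\log n$.
\end{itemize}
\end{proposition}

\begin{proof}
In (i) we have $f=x^iy^jg(x^uy^w)$ with integers $u,w$ and a polynomial $g$ in one variable. Each value is a power of $2$ times one of at most $(|u|+|w|)n$ numbers $g(2^m)$. In (ii) and (iii) no non-zero value has a prime factor exceeding $2n$.
\end{proof}

\section{Statement of the results}\label{sec3}

Our first theorem proves $(ET_f)$, in a stronger form, for the class of polynomials described in the introduction.

\begin{theorem}\label{thm1}
Let $f$ be mixed of total degree $D$, and suppose that $f$ does not contain both $x^D$ and $y^D$. Then every finite set $A\subset\ZZ$ satisfies
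$$|A|\le C\,(r_f(A)+1).$$
\end{theorem}

We shall deduce this from two theorems on pairs of sets.

\begin{theorem}\label{thm2}
Let $f$ be mixed and not triangular. Then all finite sets $A,B\subset\ZZ$ satisfy
$$\min(|A|,|B|)\le C\,(r_f(A,B)+1).$$
\end{theorem}

\begin{theorem}\label{thm3}
Let $f$ be mixed and triangular, and let $0<\varepsilon\le1$. Suppose that $A,B\subset\ZZ$ are finite and that $|a|^d\ge|b|^{(1+\varepsilon)d'}$ for all $a\in A$ and $b\in B$. Then
$$\min(|A|,|B|)\le C_\varepsilon\,(r_f(A,B)+1),$$
where $C_\varepsilon$ depends only on $f$ and $\varepsilon$.
\end{theorem}

Proposition \ref{propupper} (ii) shows that the hypothesis on the monomials cannot be dropped from Theorem \ref{thm1}. Part (iii) shows that Theorem \ref{thm2} does not extend to all triangular polynomials, even to those with $d\ne d'$, and that Theorem \ref{thm3} fails for $\varepsilon=0$.

For prime factors, one suitable irreducible factor is enough.

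\begin{corollary}\label{cor1}
Let $f\in\ZZ[x,y]$ be non-zero. Suppose that $f$ has an irreducible factor which involves both variables, has total degree $D$, and does not contain both $x^D$ and $y^D$. Then every set $A$ of $n\ge C$ integers satisfies
$$\omega_f(A)\ge n/C\qquad\text{and}\qquad P_f(A)\ge (n\log n)/C.$$
\end{corollary}

The next corollary determines the exact order of the smallest possible rank. It applies for instance to $x^2+y$, to $x^3+y^2$ and to $x^2y^3-2$.

\begin{corollary}\label{cor2}
Let $f$ be mixed and not homogeneous, and suppose that the exponents of its monomials lie on a line. Then, for $n\geq C$, the minimum of $r_f(A)$ over all sets $A$ of $n$ integers lies between $n/C$ and $Cn$.
\end{corollary}

Finally we return to sums.

\begin{corollary}\label{cor3}
Let $0<\varepsilon\le1$ and $N>1$. Let $A$ be a set of $n$ positive integers, of which at least $\varepsilon n$ are at most $N$ and at least $\varepsilon n$ are at least $N^{1+\varepsilon}$. Then the sums of two distinct elements of $A$ have at least $c(\varepsilon)n$ prime factors, where $c(\varepsilon)>0$ depends only on $\varepsilon$.
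\end{corollary}

\section{Finite places}\label{sec4}

The aim of this section is Proposition \ref{propfin}. It bounds the average size of the values $f(a,b)$ in terms of differences, resultants and the rank.

From now on $f$ is mixed. We write
$$f=\ell_d(y)x^d+\dots+\ell_0(y),\qquad \ell=\ell_d.$$
For $b\in\ZZ$ with $\ell(b)\ne0$, let $\xi_{b,1},\dots,\xi_{b,d}$ be the roots of $f(x,b)$, listed with multiplicity. Let $c(b)$ be the greatest common divisor of $\ell_0(b),\dots,\ell_d(b)$. The polynomials $\ell_i$ have no common factor in $\QQ[y]$, so some $\ZZ[y]$-linear combination of them is a positive integer $C_0$. Hence $c(b)\le C_0$. The resultant of $f(x,b)$ and $f(x,b')$ is
\begin{equation}\label{eq:res}
R(b,b')=\ell(b)^d\ell(b')^d\prod_{j,k}(\xi_{b,j}-\xi_{b',k}).
\end{equation}
It is a polynomial in $b,b'$ with integer coefficients, and therefore
\begin{equation}\label{eq:ressize}
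\log|R(b,b')|\le C\log\max(2,|b|,|b'|).
\end{equation}

We call a pair $(A,B)$ of non-empty finite sets of integers \emph{admissible} if $\ell(b)$, $f(a,b)$ and $R(b,b')$ are non-zero for all $a\in A$ and all $b,b'\in B$ with $b\ne b'$.

\begin{lemma}\label{lemadm}
If $|A|,|B|\ge n\ge4dd'$, then there is an admissible pair of subsets $A'\subseteq A$ and $B'\subseteq B$ with $|A'|,|B'|\ge n/(8dd')$.
\end{lemma}

\begin{proof}
Remove from $B$ the at most $d'$ zeros of $\ell$. For each $\xi\in\bar\QQ$ the polynomial $f(\xi,y)$ is non-zero, because $f$ has no factor in $\QQ[x]$. Hence each $f(x,b)$ shares a root with $f(x,b')$ for at most $dd'$ other values $b'$. A greedy choice gives a set $B'$ of $\lfloor n/(4dd')\rfloor$ elements for which the polynomials $f(x,b)$ are pairwise coprime. We obtain $A'$ by removing from $A$ the roots of these polynomials, of which there are at most $n/4$.
\end{proof}

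Let $(A,B)$ be admissible, and let $\alpha_a>0$, $a\in A$, be real weights. We put
\begin{align*}
X&=\frac1{d|B|}\sum_{a,b}\alpha_a\log|f(a,b)|, &
Y&=\sum_{a\ne a'}\alpha_a\alpha_{a'}\log|a-a'|,\\
Z&=\frac1{(d|B|)^2}\sum_{b\ne b'}\log|R(b,b')|, &
m(a)&=\max_{b\in B}\log|f(a,b)|.
\end{align*}

\begin{proposition}\label{propfin}
Let $r=r_f(A,B)$. For every integer $K\ge1$ we have
$$2X\le Y+\Bigl(1+\frac dK\Bigr)Z+r\sum_a\Bigl(\alpha_a^2+\frac{2K\alpha_a}{|B|}\Bigr)m(a)+2\log C_0\sum_a\alpha_a.$$
\end{proposition}

The proof needs two lemmas. For a prime $p$ we define $X_p,Y_p,Z_p$ and $m_p(a)$ by replacing $\log|\cdot|$ with $v_p$ in the definitions above. We also put
$$W_p=\frac1{d|B|}\sum_{a,b}\alpha_av_p(c(b)).$$

\begin{lemma}\label{lemlocal}
For every prime $p$ we have
$$2X_p\le Y_p+\Bigl(1+\frac dK\Bigr)Z_p+2W_p+\sum_a\Bigl(\alpha_a^2+\frac{2K\alpha_a}{|B|}\Bigr)m_p(a).$$
\end{lemma}

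\begin{proof}
Write $v=v_p$. For $\xi,\zeta\in\bar\QQ$ put
$$\kappa(\xi,\zeta)=v(\xi-\zeta)-\min(0,v(\xi))-\min(0,v(\zeta))\in[0,\infty].$$
This is the valuation of the determinant of two primitive coordinate vectors of $\xi$ and $\zeta$ on the projective line. It satisfies the ultrametric inequality, so $\kappa\ge t$ is an equivalence relation for each $t>0$. Gauss's lemma gives $v(c(b))=v(\ell(b))+\sum_j\min(0,v(\xi_{b,j}))$. Together with (\ref{eq:res}), this yields
\begin{equation}\label{eq:kappa}
\begin{gathered}
v(a-a')=\kappa(a,a'),\qquad v(f(a,b))=v(c(b))+\sum_j\kappa(a,\xi_{b,j}),\\
v(R(b,b'))\ge\sum_{j,k}\kappa(\xi_{b,j},\xi_{b',k}).
\end{gathered}
\end{equation}

For an equivalence class $U$ at level $t$, let $k_b(U)$ be the number of $j$ with $\xi_{b,j}\in U$, and put
$$\alpha(U)=\sum_{a\in A\cap U}\alpha_a,\qquad\beta(U)=\frac1{d|B|}\sum_bk_b(U).$$
By (\ref{eq:kappa}) we have
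\begin{equation}\label{eq:layer}
X_p-W_p=\int_0^\infty\sum_U\alpha(U)\beta(U)\,dt.
\end{equation}
Only classes with $\beta(U)>0$ contribute, and $a$ can lie in such a class only if $t\le m_p(a)$.

If $k_b(U)>0$ for at most $K$ elements $b$, then $\beta(U)\le K/|B|$. Otherwise $\sum_{b'\ne b}k_{b'}(U)\ge K$ for every $b$. Since $k_b(U)\le d$, it then follows that
$$\sum_bk_b(U)^2\le\frac dK\sum_{b\ne b'}k_b(U)k_{b'}(U),$$
and we use $2\alpha(U)\beta(U)\le\alpha(U)^2+\beta(U)^2$. In both cases
$$2\alpha(U)\beta(U)\le\sum_{\substack{a,a'\in U\\ a\ne a'}}\alpha_a\alpha_{a'}+\frac{1+d/K}{(d|B|)^2}\sum_{b\ne b'}k_b(U)k_{b'}(U)+\sum_{a\in U}\Bigl(\alpha_a^2+\frac{2K\alpha_a}{|B|}\Bigr).$$
We sum this over the classes with $\beta(U)>0$ and integrate over $t$. The lemma then follows from (\ref{eq:kappa}) and (\ref{eq:layer}).
\end{proof}

The second lemma is an instance of Carath\'eodory's theorem on convex cones. Let $S$ be the set of primes which divide at least one value $f(a,b)$.

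\begin{lemma}\label{lemweights}
Let $e_p$, $p\in S$, be real numbers. There are weights $w_p\ge0$, at most $r$ of them non-zero, such that
$$\sum_{p\in S}w_pv_p(f(a,b))=\log|f(a,b)|\quad\text{for all }a,b,\qquad\sum_{p\in S}w_pe_p\le\sum_{p\in S}e_p\log p.$$
\end{lemma}

\begin{proof}
The weights $w_p=\log p$ satisfy both displayed conditions. Among all non-negative weights which satisfy them, choose one with the smallest support. The vectors $V_p=(v_p(f(a,b)))_{a,b}$ span a real vector space of dimension $r$. If the support has more than $r$ elements, then there is a non-trivial relation $\sum u_pV_p=0$ on it. The $V_p$ are non-zero and have non-negative entries, so the $u_p$ take both signs. After changing all signs if necessary, we have $\sum u_pe_p\le0$. We now replace $w$ by $w+\theta u$ and increase $\theta\geq 0$ until a coordinate vanishes. This preserves both conditions and reduces the support, a contradiction.
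\end{proof}

\begin{proof}[Proof of Proposition \ref{propfin}]
We apply Lemma \ref{lemweights} with $e_p=Y_p+(1+d/K)Z_p+2W_p$. The numbers $a-a'$, $R(b,b')$ and $c(b)$ are non-zero integers, so
$$\sum_{p\in S}w_pe_p\le\sum_{p\in S}e_p\log p\le Y+\Bigl(1+\frac dK\Bigr)Z+2\log C_0\sum_a\alpha_a.$$
Moreover $\sum_pw_pX_p=X$. All terms of $\sum_pw_pv_p(f(a,b))$ are non-negative, and hence $w_pm_p(a)\le m(a)$ for each $p$. It remains to multiply the inequality of Lemma \ref{lemlocal} by $w_p$ and to sum over the at most $r$ primes with $w_p\ne0$.
\end{proof}

\section{The infinite place}\label{sec5}

In this section we bound $2X-Y-Z$ from below. We first describe the complex roots of $f(x,b)$.

Since $f$ is mixed, $f(0,y)\ne0$. By the Newton--Puiseux theorem at $y=\infty$, the roots of $f$ as a polynomial in $x$ are convergent Puiseux series with non-zero leading terms $\gamma_jy^{\lambda_j}$, where $\lambda_1,\dots,\lambda_d\in\QQ$. So there is $b_0\ge2$ such that, with a suitable numbering,
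\begin{equation}\label{eq:puiseux}
\bigl|\log|\xi_{b,j}|-\lambda_j\log|b|\bigr|\le C\qquad\text{for }|b|\ge b_0.
\end{equation}
Let $\lambda'_1,\dots,\lambda'_{d'}$ be the corresponding exponents of the polynomial $f(y,x)$. For $t,t'\ge0$ we define
$$\Delta(t,t')=\max\Bigl(\max_j|t-\lambda_jt'|,\ \max_k|t'-\lambda_k't|\Bigr).$$

\begin{lemma}\label{lemnewton}
If $\Delta(t,t')=0$ and $(t,t')\ne(0,0)$, then $f$ is triangular and $dt=d't'$.
\end{lemma}

\begin{proof}
Clearly $t$ and $t'$ are both positive. Put $\theta=t/t'$, so that all $\lambda_j$ equal $\theta$ and all $\lambda_k'$ equal $1/\theta$. Expressing $\ell_i/\ell$ as a symmetric function of the roots, we obtain
$$\deg\ell_i\le\deg\ell+(d-i)\theta,$$
with equality for $i=0$. Hence $d'=\deg\ell+d\theta\ge d\theta$. By symmetry $d\ge d'/\theta$. It follows that $\theta=d'/d$ and $\deg\ell=0$. Thus $\deg\ell_i\le(d-i)d'/d$ for all $i$, which says that $f$ is triangular.
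\end{proof}

Now let $(A,B)$ be admissible, and take $\alpha_a=1/|A|$. For real $u$ we put
$$G(u)=\frac{|\{a\in A:\log|a|>u\}|}{|A|}-\frac{|\{(b,j):\log|\xi_{b,j}|>u\}|}{d|B|}.$$

\begin{proposition}\label{propinf}
Suppose that $T\ge1$, and that $1\le|a|\le e^{2T}$ and $b_0\le|b|\le e^{2T}$ for all $a\in A$ and $b\in B$. Then
$$2X-Y-Z\ge\int_{-\infty}^\infty G(u)^2\,du-CT\Bigl(\frac1{|A|}+\frac1{|B|}\Bigr)-3.$$
\end{proposition}

Some of the numbers $a-\xi_{b,j}$ may be very small, so the proof uses a regularized logarithmic kernel. For $1/2\le\rho<1$ and non-zero complex numbers $z,w$ with $|w|\le|z|$, put
$$L(z,w)=L(w,z)=\log|z-\rho w|.$$
This is consistent when $|z|=|w|$.

\begin{lemma}\label{lemenergy}
Let $z_i$ be finitely many non-zero complex numbers, not necessarily distinct, and let $x_i$ be real numbers with sum zero. Then
$$-\sum_{i,j}x_ix_jL(z_i,z_j)\ge\int_{-\infty}^\infty\Bigl(\sum_{\log|z_i|>u}x_i\Bigr)^2du.$$
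\end{lemma}

\begin{proof}
Let $u_i=\log|z_i|$ and $\phi_i=\arg z_i$. Expanding the logarithm gives
$$L(z_i,z_j)=\max(u_i,u_j)-\sum_{k\ge1}\frac{\rho^k}k\,e^{-k|u_i-u_j|}\cos k(\phi_i-\phi_j).$$
The kernels $e^{-k|u-u'|}$ and $\cos k(\phi-\phi')$ are positive semi-definite, and so is their product. Therefore the left hand side of the assertion is at least
$$-\sum_{i,j}x_ix_j\max(u_i,u_j)=-\frac12\sum_{i,j}x_ix_j|u_i-u_j|.$$
Here we used $\sum x_i=0$. On writing $|u_i-u_j|=\int(1_{u_i>u}-1_{u_j>u})^2du$ and using $\sum x_i=0$ again, we see that this equals the stated integral.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propinf}]
We factor $f(a,b)$ and $R(b,b')$ in terms of the roots. The leading coefficients contribute
$$\frac2{d|B|^2}\sum_b\log|\ell(b)|\ge0$$
to $2X-Y-Z$. Hence $2X-Y-Z$ is at least
\begin{equation}\label{eq:roots}
\frac2{d|A||B|}\sum_{a,b,j}\log|a-\xi_{b,j}|-\frac1{|A|^2}\sum_{a\ne a'}\log|a-a'|-\frac1{(d|B|)^2}\sum_{b\ne b'}\sum_{j,k}\log|\xi_{b,j}-\xi_{b',k}|.
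\end{equation}

By (\ref{eq:puiseux}), all the points $a$ and $\xi_{b,j}$ have modulus between $e^{-CT}$ and $e^{CT}$. Since $|f(a,b)|\ge1$ and $|\ell(b)|\le e^{CT}$, we also have $|a-\xi_{b,j}|\ge e^{-CT}$, with a larger $C$. We may therefore choose $\rho=1-e^{-C_1T}\ge1/2$, with $C_1$ depending only on $f$, so that $(1-\rho)|z|\le|a-\xi_{b,j}|$ for each of our points $z$ and all $a,b,j$. Then
$$L(a,\xi_{b,j})\le\log|a-\xi_{b,j}|+\log2.$$
For $|w|\le|z|$ we have $|z-\rho w|^2\ge\rho|z-w|^2$ and $|z-\rho w|\ge(1-\rho)|z|$. So any two of our points satisfy
$$L(z,w)\ge\log|z-w|-\tfrac12\qquad\text{and}\qquad L(z,w)\ge-CT.$$

We use these three inequalities to replace the logarithms in (\ref{eq:roots}) by $L$, and to insert the missing terms with $a=a'$ or $b=b'$. The missing terms have total weight $1/|A|+1/|B|$. The total loss is therefore at most $CT(1/|A|+1/|B|)+3$. The resulting expression is the quadratic form of Lemma \ref{lemenergy}, with weight $1/|A|$ at each $a$ and weight $-1/(d|B|)$ at each $\xi_{b,j}$. The proposition follows from that lemma.
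\end{proof}

\section{Proofs}\label{sec6}

In this section we prove the theorems and their corollaries. We begin with two special situations. In the first, the elements of $A$ are much larger than those of $B$, and their sizes are otherwise arbitrary.

\begin{lemma}\label{lemfar}
There are constants $M\geq 2$ and $u_0$, depending only on $f$, with the following property. Let $(A,B)$ be admissible with $|A|,|B|\ge n$, and let $u\ge u_0$. If $|b|\le e^u$ for all $b\in B$ and $|a|\ge e^{Mu}$ for all $a\in A$, then $r_f(A,B)\ge n/(8d+8)$.
\end{lemma}

\begin{proof}
Put $\tau=Mu$, $h_a=\log|a|$ and $r=r_f(A,B)$. If $M\ge d'+2$ and $u_0$ is large, then $|a|$ is at least $2d$ times the absolute value of each coefficient of $f(x,b)$. Consequently $|a|^d/2\le|f(a,b)|\le|a|^{d+1}$, and so
$$\frac1d\log|f(a,b)|\ge\frac34h_a,\qquad m(a)\le(d+1)h_a.$$
We choose the weights $\alpha_a=\tau/(4|A|h_a)$. They satisfy
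$$\alpha_a\le\frac1{4|A|},\qquad\sum_a\alpha_a\le\frac14,\qquad\sum_a\alpha_ah_a=\frac\tau4.$$
It follows that $2X\ge3\tau/8$. From $\log|a-a'|\le h_a+h_{a'}$ we get $Y\le\tau/8$, and (\ref{eq:ressize}) gives $Z\le Cu$. Proposition \ref{propfin} with $K=1$ now yields
$$\frac\tau4\le C_2u+\frac{(d+1)r\tau}n,$$
where $C_2$ depends only on $f$ and not on $M$. We take $M\ge8C_2$, and the lemma follows.
\end{proof}

In the second situation, each of the two sets lies in a narrow logarithmic range.

\begin{lemma}\label{lemnear}
For each $\delta>0$ there are $\eta\in(0,1]$ and $C_\delta$, depending only on $f$ and $\delta$, with the following property. Let $(A,B)$ be admissible with $|A|,|B|\ge n\ge C_\delta$. Suppose that
$$t\le\log|a|\le(1+\eta)t,\qquad t'\le\log|b|\le(1+\eta)t'$$
for all $a\in A$ and $b\in B$, and that $|t-\lambda_jt'|\ge\delta\max(t,t')$ for some $j$. Then $r_f(A,B)\ge n/C_\delta$.
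\end{lemma}

\begin{proof}
Put $T=\max(t,t')$ and $r=r_f(A,B)$, and take $\alpha_a=1/|A|$. Each set contains at least $n$ integers, so $t,t'\ge\frac12\log((n-1)/2)$. In particular, for large $n$ the hypotheses of Proposition \ref{propinf} hold.

The numbers $\log|a|$ are within $\eta T$ of $t$. By (\ref{eq:puiseux}), the numbers $\log|\xi_{b,j}|$ with the given $j$ are within $C\eta T+C$ of $\lambda_jt'$. These two groups are thus separated by an interval of length at least $\delta T-C\eta T-C$, whenever this quantity is positive. All of $A$ lies on one side of this interval, and at least a fraction $1/d$ of the roots lies on the other side. Hence $|G|\ge1/d$ on it. If $\eta$ is small and $n$ is large in terms of $f$ and $\delta$, then Proposition \ref{propinf} gives
$$2X-Y-Z\ge\frac{\delta T}{2d^2}.$$

On the other hand, $Z\le CT$ and $m(a)\le CT$. So Proposition \ref{propfin} gives
$$2X-Y-Z\le\frac{CT}K+\frac{CKrT}n+C.$$
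We fix $K$ large in terms of $f$ and $\delta$. For large $n$ the first and the last term together are at most $\delta T/(4d^2)$. Comparing the two estimates, we obtain $r\ge\delta n/(4d^2CK)$.
\end{proof}

The polynomial $f(y,x)$ is also mixed. We choose the constants in Lemmas \ref{lemfar} and \ref{lemnear} so that they serve for both polynomials. The roles of $A$ and $B$ may then be exchanged.

\begin{proof}[Proof of Theorems \ref{thm2} and \ref{thm3}]
For Theorem \ref{thm2}, let $\Omega$ be the quadrant $t,t'\ge0$. For Theorem \ref{thm3}, let $\Omega$ be the part of this quadrant where $dt\ge(1+\varepsilon/2)d't'$. By Lemma \ref{lemnewton}, the function $\Delta$ vanishes on the closed cone $\Omega$ only at the origin. It is continuous and homogeneous, so there is $\delta>0$ with
\begin{equation}\label{eq:gap}
\Delta(t,t')\ge\delta\max(t,t')\qquad\text{on }\Omega.
\end{equation}
Let $\eta$ be as in Lemma \ref{lemnear}. That lemma remains true for smaller $\eta$, so for Theorem \ref{thm3} we may assume $\eta\le\varepsilon/3$.

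Let $k=\lfloor\min(|A|,|B|)/4\rfloor$. We may suppose that $k$ is large, since otherwise the assertions hold with a large constant. Passing to subsets does not increase the rank, so we may also suppose that $|A|=|B|=4k$. Order $A$ so that $|a_1|\le\dots\le|a_{4k}|$, and put
$$u_A=\log|a_k|,\qquad U_A=\log|a_{3k+1}|.$$
Define $u_B$ and $U_B$ in the same way. Both $u_A$ and $u_B$ are at least $\log((k-1)/2)$, and thus at least $u_0$.

Suppose first that $U_A\ge Mu_B$. We apply Lemma \ref{lemadm} to the last $k$ elements of $A$ and the first $k$ elements of $B$. Then Lemma \ref{lemfar} with $u=u_B$ gives $r_f(A,B)\ge k/C$. The case $U_B\ge Mu_A$ is symmetric.

In the remaining case we have
$$U_A<Mu_B\le MU_B<M^2u_A,$$
and likewise $U_B<M^2u_B$. The interval $[u_A,M^2u_A]$ is covered by $J=\lceil2\log M/\log(1+\eta)\rceil$ intervals of the form $[t,(1+\eta)t]$. Hence there is $t>0$ such that at least $2k/J$ elements $a\in A$ have $\log|a|\in[t,(1+\eta)t]$. In the same way we find $t'>0$ and at least $2k/J$ elements $b\in B$ with $\log|b|\in[t',(1+\eta)t']$.

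The point $(t,t')$ lies in $\Omega$. This is clear for Theorem \ref{thm2}. For Theorem \ref{thm3}, the hypothesis gives $d(1+\eta)t\ge(1+\varepsilon)d't'$, and we have $(1+\varepsilon)/(1+\varepsilon/3)\ge1+\varepsilon/2$. By (\ref{eq:gap}), after exchanging the variables if necessary, there is $j$ with $|t-\lambda_jt'|\ge\delta\max(t,t')$. We apply Lemma \ref{lemadm} to the two subsets just found, and then Lemma \ref{lemnear}. This gives
$$r_f(A,B)\ge\frac k{4dd'JC_\delta},$$
which proves both theorems.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Split $A$ into disjoint sets $A_1$ and $A_2$, each with at least $\lfloor|A|/2\rfloor$ elements, such that $|a|\ge|b|$ for all $a\in A_1$ and $b\in A_2$. Then $r_f(A)\ge r_f(A_1,A_2)$. If $f$ is not triangular, we apply Theorem \ref{thm2}.

If $f$ is triangular, then $d\ne d'$ by hypothesis. Replacing $f$ by $f(y,x)$ does not change $r_f(A)$, so we may suppose that $d>d'$. With $\varepsilon=\min(1,d/d'-1)$ we have $|a|^d\ge|b|^{(1+\varepsilon)d'}$ on $A_1\times A_2$, and we apply Theorem \ref{thm3}.
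\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $g\in\ZZ[x,y]$ be the given irreducible factor, taken primitive. Then $g$ is mixed, and $g$ divides $f$ in $\ZZ[x,y]$. Remove from $A$ the boundedly many integers $z$ for which $f(z,y)$ or $f(x,z)$ vanishes identically. On the remaining elements, join $a\ne b$ by an edge if $f(a,b)f(b,a)=0$. This graph has degree at most $2\deg f$, so it has an independent set $A'$ with $|A'|\ge n/C$.

For distinct $a,b\in A'$, the integer $g(a,b)$ divides the non-zero integer $f(a,b)$. Hence $\omega_f(A)\ge r_g(A')$, and Theorem \ref{thm1} gives the first bound. The second bound follows because the $s$-th prime is $\gg s\log s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
If $f$ contained both $x^D$ and $y^D$, then the line of exponents would be $i+j=D$, and $f$ would be homogeneous. So Theorem \ref{thm1} gives the lower bound. The upper bound is Proposition \ref{propupper} (i).
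\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
We apply Theorem \ref{thm3} with $f=x+y$ to the elements of $A$ which are at least $N^{1+\varepsilon}$ and to those which are at most $N$. These two sets are disjoint and non-empty. The sums between them exceed $1$, so they generate a group of rank $r\ge1$. The theorem gives $\varepsilon n\le C_\varepsilon(r+1)\le2C_\varepsilon r$, and the number of prime factors is at least $r$.
\end{proof}

\end{document}
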